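# The Singer and Hopf conjectures for aspherical Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a compact Kähler manifold of complex dimension $n$ with a Kähler class that vanishes on $\pi_2(X)$. We prove that its universal cover carries no nonzero $L^2$ harmonic $k$-form for $k\ne n$. In particular, the Singer conjecture and the Hopf inequality $(-1)^n\chi(X)\ge0$ hold for every compact aspherical Kähler manifold. No assumption is made on curvature, projectivity or the fundamental group.

## 1. Introduction

The Singer conjecture predicts that the $L^2$-Betti numbers of a closed aspherical manifold vanish outside the middle dimension [L, Chapter 11]. In real dimension $2n$ it implies the Hopf (or Chern–Hopf–Thurston) conjecture, $(-1)^n\chi\ge0$.

### Previous results in the Kähler case

- Gromov [G] proved both conjectures when the Kähler form has a bounded primitive on the universal cover. Cao–Xavier [CX] and Jost–Zuo [JZ] allowed a primitive of linear growth, which covers nonpositive sectional curvature.
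- The Hopf inequality holds for projective manifolds with nef cotangent bundle; see Liu–Maxim–Wang [LMW]. Extending Arapura–Wang [AW], Deng–Wang [DW1] proved it for aspherical projective manifolds whose fundamental group has an almost faithful linear representation. For complex representations, they also proved that $L^2$ holomorphic $p$-forms vanish for $p<n$ [DW2].
- The Singer conjecture is treated for complex surfaces in [ADL], and for varieties with semismall Albanese map and residually finite fundamental group in [DL].
- Arapura [Ar] formulated a vanishing conjecture that would imply the Singer conjecture for projective manifolds with residually finite fundamental group. He proved it for varieties with finite Albanese map and for Kodaira fibrations.

In dimension at least three, each of these results needs a hypothesis beyond asphericity.

### New results

**Theorem A.** Let $X$ be a connected compact Kähler manifold of dimension $n\ge1$, and let $\widetilde X\to X$ be a connected Galois covering with group $\Gamma$. Suppose that some Kähler class lies in the image of $H^2(\Gamma,\mathbb R)\to H^2(X,\mathbb R)$. Then every $L^2$ harmonic $k$-form on $\widetilde X$ with $k\neq n$ is zero.

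In particular, the Singer conjecture holds for all compact aspherical Kähler manifolds.

For the universal cover, Hopf's exact sequence $\pi_2(X)\to H_2(X)\to H_2(\pi_1X)\to0$ shows that the hypothesis means that a Kähler class vanishes on $\pi_2(X)$. Such manifolds are called *symplectically aspherical Kähler* [DDJ]. They include all compact aspherical Kähler manifolds and their closed complex submanifolds.

**Corollary B.** Let $X$ be a connected compact Kähler manifold of dimension $n$ with a Kähler class vanishing on $\pi_2(X)$.

1. $(-1)^n\chi(X)\ge|\operatorname{sign}(X)|\ge0$.
2. $(-1)^{n-p}\chi(X,\Omega_X^p)\ge0$ for every $p$.
3. If $X_j\to X$ is a tower of connected finite Galois coverings with $\bigcap_j\pi_1(X_j)=1$, then $b_k(X_j)/\deg(X_j/X)\to0$ for $k\ne n$.
4. $\chi(X,P)\ge0$ for every perverse sheaf $P$ constructible with respect to a complex Whitney stratification whose strata have smooth closures.

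For aspherical manifolds, part 2 was conjectured by Arapura–Maxim–Wang [AMW]. We do not treat non-Kähler manifolds, or perverse sheaves with arbitrary singularities.

### Method

Our argument has a loose parallel in the strategy that Arapura and Patel [AP] use for moduli of curves and abelian varieties. They read an Euler characteristic as an intersection with the zero section of a logarithmic cotangent bundle, and obtain its sign from nefness. They then transport positivity by gluing along a closed subvariety and by deformation to the normal cone.

Under our hypothesis $\Omega^1_X$ need not be nef. A double cover of an abelian surface branched along a smooth ample curve is an example. However, $\Omega^1_X$ is the conormal bundle of the diagonal, and it becomes positive after twisting by a large Kähler class. We apply gluing and deformation to the normal cone to this twisted positivity, using Kähler potentials. On $(\widetilde X\times\widetilde X)/\Gamma$, the twist can be moved almost entirely onto one factor, while the geometry near the zero section of the normal cone stays fixed.

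The outcome is the following estimate. Let $M\to Y$ be a connected covering of infinite degree, not necessarily Galois, of a compact Kähler manifold. Call a form on $M$ *periodic* if it is pulled back from $Y$.

**Theorem C.** Let $S\subset M$ be a connected compact complex submanifold and $\omega_0$ a periodic Kähler form. There is a constant $A$ with the following property. If $\eta$ is a periodic Kähler form such that
$$\eta-\omega_0\ \text{is exact on }M,\qquad \eta|_S=\omega_0|_S,\tag{1}$$
then every smooth closed $L^2$ form $\beta$ of degree $2\dim S$ satisfies
$$\Big|\int_S\beta\Big|\le A\,\|\beta\|_{L^2(M,\eta)}.$$

The point is that $A$ does not depend on $\eta$, which may degenerate. Theorem A follows by taking $S$ to be the diagonal and $\beta$ the kernel of the harmonic projection.

The proof uses mass concentration and gluing in the style of Demailly–Păun [DP], and Demailly's Bergman kernel regularization [D1]. Playing a compact subvariety against the infinite volume of a covering is an idea found in Napier–Ramachandran [NR]. Turning positivity on a blow-up into a standard neighbourhood goes back to McDuff–Polterovich [MP].

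## 2. Conventions and tools

Until Section 7, $M$, $S$ and $\omega_0$ are as in Theorem C, and $N=\dim M$. We write $dd^c=i\partial\bar\partial$. A function is $\kappa$-psh if its sum with each local potential of $\kappa$ is plurisubharmonic (psh).

Periodic Kähler metrics are complete and mutually comparable. They have bounded geometry and infinite volume.

### Three standard theorems

**(CY)** [CY, Theorem 4.4] If $\kappa$ is a periodic Kähler form and $F\in C_c^\infty(M,\mathbb R)$, there is a bounded smooth function $u$ with
$$(\kappa+dd^cu)^N=e^{u+F}\kappa^N,\qquad C^{-1}\kappa\le\kappa+dd^cu\le C\kappa$$
for some $C>0$. The cited theorem applies to any complete Kähler manifold of bounded geometry.

In the next two statements, $\psi$ is psh on a ball in $\mathbb C^N$, and $C$ depends only on the ball.

**(H)** [H, Theorem 4.4.2] If $\gamma$ is a $\bar\partial$-closed $(0,1)$-form with $\int|\gamma|^2e^{-\psi}<\infty$, then $\gamma=\bar\partial v$ with $\int|v|^2e^{-\psi}\le C\int|\gamma|^2e^{-\psi}$.

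**(OT)** [OT] If $\psi(x)>-\infty$, there is a holomorphic $f$ with $f(x)=1$ and $\int|f|^2e^{-\psi}\le Ce^{-\psi(x)}$.

### A maximum principle

Lift to $M$ a finite partition of unity on $Y$ subordinate to coordinate balls. This gives functions $\lambda_i$, each supported in a lifted ball with centre $x_i$. Fix a base point $o$. The function $r=\sum_i\operatorname{dist}(o,x_i)\lambda_i\ge0$ is smooth and proper. Its form $dd^cr$ is bounded, because $\sum\lambda_i=1$ and the coefficients of overlapping terms differ by a bounded amount.

Maximizing $v-r/j$ gives:

**(Max)** If $v$ is smooth and bounded above, there are points $y_j$ with $v(y_j)\to\sup v$ and $dd^cv(y_j)\le o(1)\,\omega_0$.

### Regularized maxima

Let $\operatorname{rmax}$ be the regularized maximum of [D2, I.5.18], with all parameters equal to $1$. It is smooth and symmetric, and $\max\le\operatorname{rmax}\le\max+1$. An argument that is at least $2$ below another can be omitted, and $\operatorname{rmax}(t)=t$. At each point, $dd^c\operatorname{rmax}(f_1,\dots,f_p)$ dominates a convex combination of the $dd^cf_i$.

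We will use the following patching construction. Let $\{U_i\}$ be a locally finite open cover of a manifold. Let $\xi_i$ be smooth functions with values in $[0,1]$ and support in $U_i$, such that near each point some $\xi_i$ equals $1$. If $f_i\in C^\infty(U_i)$ and $|f_i-f_j|\le C$ on overlaps, then
$$x\longmapsto\operatorname*{rmax}_{i\,:\,x\in U_i}\big(f_i(x)+(C+2)\xi_i(x)\big)\tag{2}$$
is smooth. Indeed, the $i$-th argument can be omitted wherever $\xi_i=0$.

### A defining function for $S$

Cover $S$ by finitely many charts $(y_j,w_j)$ in which $S=\{w_j=0\}$. Choose cutoffs $\theta_j\ge0$ supported in these charts, with $\sum\theta_j>0$ on $S$. Fix a smooth function $\rho:M\to[0,1]$ that vanishes exactly on $S$, equals $\sum\theta_j|w_j|^2$ near $S$, and equals $1$ outside a compact set.

The quadratic part of $\rho$ is a Hermitian metric $q$ on the normal bundle $\pi:\mathcal N\to S$. At points of $S$, the form $dd^c\rho$ is semipositive with kernel $TS$.

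Let $\mu:\widehat M\to M$ be the blow-up of $S$, with exceptional divisor $E$. Locally $\rho\circ\mu$ is the squared modulus of an equation of $E$ times a positive smooth function. Hence $dd^c\log\rho$ extends from $M\setminus S$ to a smooth closed compactly supported form $\sigma$ on $\widehat M$.

On the fibres of $E\to S$, the form $\sigma$ is a Fubini–Study form. The tangent spaces of these fibres are exactly the null spaces of the semipositive form $\mu^*\omega_0$. We can therefore fix $b>0$ such that
$$\Omega_0:=\mu^*\omega_0+b\sigma\quad\text{is Kähler on }\widehat M.\tag{3}$$
The function $t\mapsto\log(e^t+\varepsilon^2)$ is convex with derivative in $(0,1)$. So (3) implies
$$b\,dd^c\log(\rho+\varepsilon^2)\ge-\omega_0\qquad(\varepsilon>0).\tag{4}$$
The choices of $\rho$ and $b$ do not involve $\eta$.

## 3. Invariance of the Hodge norm

Let $\overline H^k$ be the reduced $L^2$-cohomology of $M$: the closed $L^2$ $k$-forms modulo the closure of $dC_c^\infty$. This space is the same for comparable metrics. Each such metric $\eta$ gives a quotient norm $\|\cdot\|_\eta$ on it.

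**Lemma 3.1.** Let $\eta$ be a periodic Kähler form, and suppose that $\eta'=\eta+dd^c\Phi$ is Kähler, where $\Phi\in C_c^\infty(M,\mathbb R)$. Then $\|\cdot\|_\eta=\|\cdot\|_{\eta'}$ on $\overline H^k$.

*Proof.* Both metrics are complete. For either one, each class has a unique $L^2$ harmonic representative. It is obtained by orthogonal projection and realizes the quotient norm. By the Kähler identities, the $L^2$ harmonic forms are stable under the type projections, the Lefschetz operator and its adjoint.

Three structures on $\overline H^*$ are the same for the two metrics.

- *The pairing* $Q(\alpha,\beta)=\int_M\alpha\wedge\beta$, which does not involve the metric.
- *The Lefschetz operator* $L$. For a smooth closed $\alpha$, we have $(\eta'-\eta)\wedge\alpha=d(d^c\Phi\wedge\alpha)$, and this primitive has compact support.
- *The type decomposition.* Harmonic projection preserves type, so $\overline H^{p,q}$ is the set of classes of closed $L^2$ forms of type $(p,q)$.

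Consequently the decomposition of a class into terms $L^jx$, with $x\in\overline H^{p,q}$ and $L^{N-p-q+1}x=0$, is the same for both metrics. It is orthogonal for both. The harmonic representative of such an $x$ is pointwise primitive, so Weil's formula for the Hodge star gives
$$\|L^jx\|^2=c(N,p,q,j)\,Q(L^{N-p-q}x,\bar x)$$
with a universal constant. The norms therefore agree. ∎

## 4. Potentials with compact polar set

We first use the infinite volume of $M$ to produce an arbitrarily strong pole along $S$. All constants in this section may depend on the Kähler form.

**Lemma 4.1.** Let $\kappa$ be a periodic Kähler form and let $c>0$. There is a $\kappa$-psh function $u\le0$ with
$$u\le c\log\rho+C,\qquad\int_M(1-e^u)\,\kappa^N<\infty.$$

*Proof.* For $0<\varepsilon\le1$, put
$$\psi_\varepsilon=\log\frac{\rho+\varepsilon^2}{1+\varepsilon^2}\le0.$$
These functions are supported in the compact set $K=\operatorname{supp}(1-\rho)$. By (4), there is $\delta\in(0,c]$ such that
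$$\kappa_\varepsilon:=\kappa+\delta\,dd^c\psi_\varepsilon\ge\kappa/2$$
for all $\varepsilon$. Choose a smooth $\xi:M\to[1,2^N]$ equal to $2^N$ on $K$ and to $1$ outside a compact set $K'\supset K$. Then
$$f_\varepsilon:=\xi\,e^{-c\psi_\varepsilon}\,\kappa_\varepsilon^N/\kappa^N$$
is at least $1$ everywhere and equals $1$ outside $K'$. By (CY), there is a bounded solution of
$$(\kappa+dd^cu_\varepsilon)^N=e^{u_\varepsilon}f_\varepsilon\,\kappa^N.\tag{5}$$

*Upper bounds.* Apply (Max) to $u_\varepsilon$. Since $f_\varepsilon\ge1$, equation (5) gives $u_\varepsilon\le0$.

Next apply (Max) to $u_\varepsilon-c\psi_\varepsilon$. At the resulting points,
$$0<\kappa+dd^cu_\varepsilon\le\kappa+c\,dd^c\psi_\varepsilon+o(1)\kappa\le(c/\delta+o(1))\,\kappa_\varepsilon.$$
Thus (5) gives
$$e^{u_\varepsilon-c\psi_\varepsilon}\le C_1:=(c/\delta)^N\quad\text{on }M.\tag{6}$$

*A mass bound.* Fix $\varepsilon$, and set
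$$v=-u_\varepsilon,\qquad\lambda=\frac{1-e^{-v}}{v},\qquad g=e^{u_\varepsilon}(f_\varepsilon-1),$$
with $\lambda=1$ where $v=0$. The function $\lambda$ is smooth and has positive infimum. The function $g$ is nonnegative and supported in $K'$. Define
$$\Theta=\sum_{j=0}^{N-1}\kappa^j\wedge(\kappa+dd^cu_\varepsilon)^{N-1-j},\qquad\mathcal Lh=\frac{dd^ch\wedge\Theta}{\kappa^N}.$$
The form $\Theta$ is closed, positive and comparable to $\kappa^{N-1}$. Equation (5) becomes
$$-\mathcal Lv+\lambda v=g.$$

Exhaust $M$ by increasing smooth relatively compact domains $D_j$. Solve the linear problem $-\mathcal Lv_j+\lambda v_j=g$ on $D_j$ with zero boundary values. The ordinary maximum principle gives $0\le v_j\le v_{j+1}\le v$ on $D_j$. The outward conormal derivative of $v_j$ is nonpositive, so Stokes' theorem gives
$$\int_{D_j}\lambda v_j\,\kappa^N\le\int_Mg\,\kappa^N.$$

By interior elliptic estimates, $v_j$ increases to a smooth solution $v_\infty$. The function $h=v-v_\infty$ is bounded and nonnegative, and satisfies $\mathcal Lh=\lambda h$. Since $\inf\lambda>0$, (Max) forces $h=0$. Monotone convergence and (6) now give
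$$\int_M(1-e^{u_\varepsilon})\kappa^N\le\int_Mg\,\kappa^N\le2^NC_1\int_{K'}\kappa_\varepsilon^N=2^NC_1\int_{K'}\kappa^N.\tag{7}$$
The last equality is Stokes' theorem. This bound is independent of $\varepsilon$.

*The limit.* Since $M$ has infinite volume, (7) prevents any sequence of the $u_\varepsilon$ from tending to $-\infty$ locally uniformly. By the compactness theorem for psh functions, some sequence with $\varepsilon\to0$ converges in $L^1_{\rm loc}$ and almost everywhere to a $\kappa$-psh function $u\le0$. The assertions follow from (6), (7) and Fatou's lemma. ∎

**Proposition 4.2.** For every periodic Kähler form $\eta$, there are a compact analytic set $Z\supset S$ and a function $\varphi\in C^\infty(M\setminus Z)$ such that:

- $dd^c\varphi\ge-\eta/2$;
- $\varphi\to-\infty$ along $Z$, and $\varphi\le b\log\rho+C$;
- $\varphi=0$ outside a compact subset of $M$.

*Proof.* Take $u$ from Lemma 4.1, with $\kappa=\eta/6$ and $c=b+1$.

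Lift a finite family of coordinate balls of $Y$ to balls $B_i=\{|z_i|<3\}$ in $M$, chosen so that the balls $\{|z_i|<1\}$ cover $M$. Lift local potentials as well, so that $\kappa=dd^ch_i$ on $B_i$. We take the coordinates and potentials to extend beyond the closed balls. Put $U_i=\{|z_i|<2\}$.

For an integer $m\ge N$, let $\mathcal H_i$ be the Hilbert space of holomorphic functions on $B_i$ with
$$\|f\|_i^2=\int_{B_i}|f|^2e^{-m(u+h_i)}\kappa^N<\infty.$$
For an orthonormal basis $(f_\nu)$, put
$$P_i=e^{-mh_i}\sum_\nu|f_\nu|^2=\sup_{\|f\|_i\le1}|f|^2e^{-mh_i}.$$
This function is smooth and has analytic zero set. Off that set, $dd^c\log P_i\ge-m\kappa$. We need four estimates, all uniform in the indices.

**(a)** *For fixed $m$, the $P_i$ are uniformly bounded and uniformly Lipschitz on $U_i$.* This follows from Cauchy's estimates, since $u\le0$.

**(b)** *We have $P_i\ge c_0e^{mu}$ for some $c_0>0$.* This is (OT).

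**(c)** *We have $P_j\le C_2P_i$ on $U_i\cap U_j$, with $C_2\ge1$ independent of $m$.*

Let $x\in U_i\cap U_j$. There is a $z_i$-coordinate ball $W\subset B_i\cap B_j$ centred at $x$, of radius independent of $x,i,j$. On $W$, write $h_i-h_j=2\operatorname{Re}G$ with $G$ holomorphic. Given $\|f\|_j\le1$, put $f'=fe^{mG}$. Then
$$|f'|^2e^{-mh_i}=|f|^2e^{-mh_j}.$$

Let $\zeta$ be a standard cutoff supported in $W$ and equal to $1$ on the concentric ball of half the radius. Solve $\bar\partial v=f'\bar\partial\zeta$ on $B_i$ by (H), with the weight
$$m(u+h_i)+N\log|z_i-z_i(x)|^2.$$
The solution is holomorphic near $x$, and the logarithmic pole forces $v(x)=0$. The last term of the weight is uniformly bounded on $\operatorname{supp}\bar\partial\zeta$ and uniformly bounded above on $B_i$. Hence $\zeta f'-v\in\mathcal H_i$ has value $f'(x)$ at $x$, and its norm is bounded independently of $m$. This proves (c).

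**(d)** *We have $P_i\le C_m\rho^{mb}$ on $U_i$.*

If $\|f\|_i\le1$, Lemma 4.1 bounds $\int_{B_i}|f|^2\rho^{-mc}\kappa^N$ by a constant depending on $m$. Let $x\in U_i\setminus S$. Since $\sqrt\rho$ is Lipschitz, $\rho\le C\rho(x)$ on the coordinate ball of radius $\sqrt{\rho(x)}$ about $x$. The mean value inequality on that ball gives
$$|f(x)|^2\le C_m\,\rho(x)^{mc-N}\le C_m\,\rho(x)^{mb}.$$
The estimate extends to $S$ by continuity.

By (c), the zero sets of the $P_i|_{U_i}$ fit together into a closed analytic set $Z$. By (d), $Z$ contains $S$.

*The set $Z$ is compact.* The set $\{u<-1\}$ has finite volume by Lemma 4.1. Fix $0<\delta<1$. For all but finitely many $i$, every coordinate ball of radius $\delta$ centred in $\{|z_i|\le1\}$ therefore contains a point with $u\ge-1$. At that point, $P_i\ge c_0e^{-m}$ by (b). If $\delta$ is small enough in terms of $m$, then (a) shows that $P_i>0$ at the centre. Thus $Z$ meets only finitely many of the unit balls.

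Choose cutoffs $\xi_i$ supported in $U_i$ and equal to $1$ on $\{|z_i|\le1\}$, all given by the same function of the coordinates. On $M\setminus Z$, use (2) to define
$$\varphi_1=\frac1m\operatorname*{rmax}_i\big(\log P_i+(\log C_2+2)\xi_i\big).$$
Then $dd^c\varphi_1\ge-(1+C/m)\kappa$, with $C$ independent of $m$. Fix $m$ so large that $dd^c\varphi_1\ge-2\kappa$. The function $\varphi_1$ tends to $-\infty$ along $Z$, and (d) gives $\varphi_1\le b\log\rho+C$.

It remains to cut off at infinity. For small $\delta'>0$, the function $\varphi_2=\varphi_1-\delta'r$ satisfies $dd^c\varphi_2\ge-3\kappa$ and tends to $-\infty$ at infinity. Choose a relatively compact open neighbourhood $V$ of $Z$, and a constant $s$ with $\varphi_2+s>2$ on $\partial V$. Set
$$\varphi=\begin{cases}\varphi_2+s&\text{on }V\setminus Z,\\ \operatorname{rmax}(\varphi_2+s,0)&\text{on }M\setminus V.\end{cases}$$
This function has all the required properties. ∎

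## 5. Removing the poles outside $S$

The next lemma is a simple case of the gluing arguments of [DP] and [CT]. We include a proof because the ambient manifold is not compact.

**Lemma 5.1.** Let $(B,\Omega_0)$ be a Kähler manifold and $\Omega$ a smooth real $(1,1)$-form with $\Omega-\Omega_0$ exact. Every compact analytic set $T\subset B$ has a neighbourhood on which $\Omega+dd^cg>0$ for some smooth function $g$.

*Proof.* We use induction on $\dim T$, starting with the empty set. Let $T'$ be the singular locus of $T$, and put $T^\circ=T\setminus T'$.

Resolve $T$ by blow-ups that are isomorphisms over $T^\circ$. The result is a disjoint union of compact Kähler manifolds. The $\partial\bar\partial$-lemma on these gives a bounded smooth function $u$ on $T^\circ$ with
$$\Omega|_{T^\circ}+dd^cu=\Omega_0|_{T^\circ}.$$

Near $T$ there is a function $\ell$, smooth off $T'$ and tending to $-\infty$ along $T'$, with $dd^c\ell\ge-\Omega_0/2$. To construct it, cover $T$ by finitely many small balls, and take generators $g_{ik}$ of the ideal of $T'$ near each closed ball. The functions $\log\sum_k|g_{ik}|^2$ have bounded differences on overlaps. Patch them by (2), and multiply by a small positive constant.

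Thus $f=u+\ell$ satisfies $\Omega|_{T^\circ}+dd^cf>0$ and tends to $-\infty$ along $T'$.

By induction, there is a smooth $g'$ with $\Omega+dd^cg'>0$ on a neighbourhood $U'$ of $T'$. Choose an open set $V$ with $T'\subset V\Subset U'$. Subtract a constant from $g'$ so that
$$g'<f-2\quad\text{on }T\cap\partial V.$$
Then choose an open set $V_1$ with $T'\subset V_1\Subset V$, so small that
$$f<g'-2\quad\text{on }T\cap\partial V_1.$$

Extend $f$ smoothly to a neighbourhood of the compact set $T\setminus V_1\subset T^\circ$, and add a large multiple of the squared distance to $T^\circ$. The resulting function $\tilde f$ satisfies $\Omega+dd^c\tilde f>0$ on an open neighbourhood $W$ of $T\setminus V_1$. Shrink $W$ so that the two displayed inequalities hold for $\tilde f$ on $W\cap\partial V$ and $W\cap\partial V_1$, respectively.

Define $g$ to be $g'$ on $V_1$, to be $\operatorname{rmax}(g',\tilde f)$ on $(W\cap V)\setminus V_1$, and to be $\tilde f$ on $W\setminus V$. It is smooth on $W\cup V_1$, and $\Omega+dd^cg>0$. ∎

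**Proposition 5.2.** Let $\eta$ be a periodic Kähler form with $\eta-\omega_0$ exact on $M$. There is a function $\Phi\in C^\infty(M\setminus S)$, zero outside a compact subset of $M$, such that
$$\eta+dd^c\Phi>0,\qquad\Phi\le b\log\rho+C.$$
Here $C$ may depend on $\eta$, but $b$ is the fixed constant in (3).

*Proof.* Take $Z$ and $\varphi$ from Proposition 4.2. On $\widehat M$, the form $\Omega=\mu^*\eta+b\sigma$ differs from the Kähler form $\Omega_0$ by an exact form. Apply Lemma 5.1 to the compact analytic set $\mu^{-1}(Z)$. This gives a smooth function $g$ on $\mu^{-1}(U)$, for some open $U\supset Z$, with $\Omega+dd^cg>0$.

On $U\setminus S$, the function $h=g+b\log\rho$ satisfies $\eta+dd^ch>0$. Choose an open set $V$ with $Z\subset V\Subset U$. Subtract a constant from $h$ so that $h<\varphi-2$ on $\partial V$. Put
$$\Phi=\begin{cases}\varphi&\text{on }M\setminus V,\\ \operatorname{rmax}(\varphi,h)&\text{on }V\setminus Z,\\ h&\text{on }Z\setminus S.\end{cases}$$
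Since $\varphi\to-\infty$ along $Z$, we have $\Phi=h$ near each point of $Z\setminus S$. So $\Phi$ is smooth on $M\setminus S$, and $\eta+dd^c\Phi>0$. The upper bound holds for $\varphi$. It also holds for $h$ on $V\setminus S$, since $g$ is bounded on $\mu^{-1}(\overline V)$. ∎

## 6. Deformation to the normal cone: proof of Theorem C

**The constant.** Put $a=b/2$. On the total space of $\mathcal N$, consider
$$\vartheta=\pi^*(\omega_0|_S)+a\,dd^c\log(1+q).$$
This form is positive along the zero section, hence on a neighbourhood $W$ of it. Fix a Thom form $\tau$ of $\mathcal N$ with compact support in $W$, and set
$$A=\|\tau\|_{L^2(W,\vartheta)}.$$
This number does not involve $\eta$.

Now fix $\eta$ satisfying (1), and take $\Phi$ from Proposition 5.2.

**A family of Kähler metrics.** The form $\eta-\frac34\omega_0$ is positive on $TS$, which is the kernel of the semipositive form $dd^c\rho$ along $S$. Hence, for some large $R>0$,
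$$\eta+R\,dd^c\rho>\tfrac34\omega_0$$
on a relatively compact open neighbourhood $V$ of $S$. For $0<\varepsilon\le1$, set
$$h_\varepsilon=R\rho+a\log(\rho+\varepsilon^2)-s.$$
Choose the constant $s$ so that $h_1<\Phi-2$ on $\partial V$. The same inequality then holds for every $h_\varepsilon$. By (4),
$$\eta+dd^ch_\varepsilon\ge\tfrac14\omega_0\quad\text{on }V.$$

We have $h_\varepsilon\ge a\log\rho-s$ and $\Phi\le b\log\rho+C$, with $a<b$. So there is a neighbourhood $V_1\Subset V$ of $S$, independent of $\varepsilon$, such that $\Phi<h_\varepsilon-2$ on $V_1\setminus S$.

Define $\Phi_\varepsilon$ to be $\Phi$ outside $V$, to be $\operatorname{rmax}(\Phi,h_\varepsilon)$ on $V\setminus S$, and to be $h_\varepsilon$ on $V_1$. Then $\Phi_\varepsilon\in C_c^\infty(M)$, and $\eta_\varepsilon=\eta+dd^c\Phi_\varepsilon$ is Kähler. On $V_1$,
$$\eta_\varepsilon=\eta+R\,dd^c\rho+a\,dd^c\log(1+\rho/\varepsilon^2).\tag{8}$$

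**Rescaling.** Choose a smooth tubular neighbourhood map $e$ from a neighbourhood of the zero section of $\mathcal N$ into $M$, inducing the identity on $S$ and on its normal bundle. Put $e_\varepsilon(v)=e(\varepsilon v)$. On any given compact subset of $\mathcal N$, this map is defined and takes values in $V_1$ once $\varepsilon$ is small.

Take holomorphic coordinates $(y,w)$ with $S=\{w=0\}$, and the induced coordinates $(y,v)$ on $\mathcal N$. Then
$$e(y,v)=\big(y+O(|v|),\,v+O(|v|^2)\big).$$
Use the rescaled holomorphic coordinates $(y,w')=(y,w/\varepsilon)$ on the target. By Taylor's formula, as $\varepsilon\to0$,
$$e_\varepsilon\to\mathrm{id},\qquad\rho\to0,\qquad\rho/\varepsilon^2\to q(y,w'),\qquad\eta\to\pi^*(\eta|_S),$$
all in $C^\infty$ on compact sets.

By (8) and $\eta|_S=\omega_0|_S$, the pullback under $e_\varepsilon$ of the Riemannian metric of $\eta_\varepsilon$ converges to the metric of $\vartheta$, uniformly on $\operatorname{supp}\tau$. The forms $\tau_\varepsilon=(e_\varepsilon)_*\tau$, extended by zero, are therefore compactly supported Thom forms of $S$ in $M$ with
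$$\lim_{\varepsilon\to0}\|\tau_\varepsilon\|_{L^2(M,\eta_\varepsilon)}=A.$$

**Conclusion.** Let $\beta$ be as in the theorem. The Thom property gives $\int_S\beta=\int_M\beta\wedge\tau_\varepsilon$, and the right side depends only on $[\beta]\in\overline H^*$. By Cauchy–Schwarz and Lemma 3.1,
$$\Big|\int_S\beta\Big|\le\|[\beta]\|_{\eta_\varepsilon}\,\|\tau_\varepsilon\|_{L^2(M,\eta_\varepsilon)}=\|[\beta]\|_\eta\,\|\tau_\varepsilon\|_{L^2(M,\eta_\varepsilon)}.$$
Let $\varepsilon\to0$, and use $\|[\beta]\|_\eta\le\|\beta\|_{L^2(M,\eta)}$. ∎

## 7. Proofs of Theorem A and Corollary B

### Proof of Theorem A

Let $\omega$ be a Kähler form whose class comes from $H^2(\Gamma,\mathbb R)$. This class is nonzero, so $\Gamma$ is infinite. Using the diagonal action of $\Gamma$, put
$$M=(\widetilde X\times\widetilde X)/\Gamma,\qquad Y=X\times X.$$
Then $M\to Y$ is a connected covering of infinite degree. The diagonal of $\widetilde X\times\widetilde X$ descends to a compact complex submanifold $S\cong X$ of $M$.

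Let $p_1,p_2:M\to X$ be the projections. The principal $\Gamma$-bundles $p_1^*\widetilde X$ and $p_2^*\widetilde X$ are both isomorphic to $\widetilde X\times\widetilde X\to M$. Their classifying maps to $B\Gamma$ are thus homotopic, and so $p_1^*\omega-p_2^*\omega$ is exact on $M$. The periodic Kähler forms
$$\eta_t=t\,p_1^*\omega+(1-t)\,p_2^*\omega\qquad(0<t<1)$$
therefore all satisfy (1) with $\omega_0=\eta_{1/2}$.

Fix $k$. Let $(\alpha_j)$ be an orthonormal basis of the real $L^2$ harmonic $k$-forms on $(\widetilde X,\omega)$. By elliptic estimates and Bessel's inequality, $\sum_j|\alpha_j|^2$ is bounded. It is independent of the basis, hence $\Gamma$-invariant. If $F\subset\widetilde X$ is a fundamental domain, the $k$-th $L^2$-Betti number is
$$b_k^{(2)}=\int_F\sum_j|\alpha_j|^2\,d\mathrm{vol}.$$

On $\widetilde X\times\widetilde X$, consider the $2n$-form
$$\beta=\sum_j\mathrm{pr}_1^*\alpha_j\wedge\mathrm{pr}_2^*(*\alpha_j).$$
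The forms $*\alpha_j$ are orthonormal, so the series converges in $L^2(U\times\widetilde X)$ for every $U\Subset\widetilde X$. Its terms are closed and harmonic for the product metric. It therefore converges in $C^\infty_{\rm loc}$ to a closed form. The sum does not depend on the orthonormal basis, so it is invariant under the diagonal action and descends to $M$.

Restricting to the diagonal gives
$$\int_S\beta=b_k^{(2)}.$$
Integrating over the fundamental domain $F\times\widetilde X$ shows that the squared norm of $\beta$ for $p_1^*\omega+p_2^*\omega$ is also $b_k^{(2)}$.

On a manifold of real dimension $2n$, multiplying the metric by $t$ multiplies squared $L^2$ norms of $l$-forms by $t^{n-l}$. The form $\beta$ has degree $k$ in the first variable and degree $2n-k$ in the second. Hence
$$\|\beta\|^2_{L^2(M,\eta_t)}=\Big(\frac t{1-t}\Big)^{n-k}b_k^{(2)}.$$
Theorem C now gives a constant $A$, independent of $t$, such that
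$$\big(b_k^{(2)}\big)^2\le A^2\Big(\frac t{1-t}\Big)^{n-k}b_k^{(2)}\qquad(0<t<1).$$
Let $t\to0$ if $k<n$, and let $t\to1$ if $k>n$. In both cases $b_k^{(2)}=0$. The invariant function $\sum_j|\alpha_j|^2$ then vanishes, so there is no nonzero $L^2$ harmonic $k$-form. ∎

### Proof of Corollary B

The case $n=0$ is trivial. Otherwise apply Theorem A to the universal cover.

Let $h^{p,q}_{(2)}$ be the von Neumann dimension of the space of $L^2$ harmonic $(p,q)$-forms. It vanishes for $p+q\ne n$. Atiyah's $L^2$-index theorem [At] gives
$$\chi(X,\Omega_X^p)=\sum_q(-1)^qh^{p,q}_{(2)}=(-1)^{n-p}h^{p,n-p}_{(2)},$$
which proves part 2. Part 1 follows from the identities
$$\chi(X)=\sum_p(-1)^p\chi(X,\Omega^p_X),\qquad\operatorname{sign}(X)=\sum_p\chi(X,\Omega_X^p).$$

Part 3 follows from Lück's approximation theorem [L, Chapter 13], which identifies the limit with $b_k^{(2)}$.

For part 4 we use characteristic cycles, as in [AP]. The characteristic cycle of $P$ is $\sum_Zm_Z[T_Z^*X]$, where $Z$ runs over the closures of the connected strata and $m_Z\ge0$ [Di, Corollary 5.2.24]. Since each $Z$ is smooth, the Dubson–Kashiwara formula [Di, Theorem 4.3.25] reads
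$$\chi(X,P)=\sum_Zm_Z\,[T^*_ZX]\cdot[T_X^*X]=\sum_Zm_Z(-1)^{\dim Z}\chi(Z).$$
The restricted Kähler class vanishes on $\pi_2(Z)$. By part 1, every term is nonnegative. ∎

**Remark.** Apart from making $\Gamma$ infinite, the hypothesis on the Kähler class is used only through Proposition 5.2. It cannot be dropped. If $C$ is a curve of genus at least two, then $C\times\mathbb P^1$ has infinite fundamental group, $b_1^{(2)}>0$ and negative Euler characteristic.
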